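\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{ConQuestions}[Theorem]{Concluding Questions}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\der}{\mathrm{der}}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Special stabilizers and rational homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected linear algebraic group over an algebraically closed field, and let $H$ be a closed subgroup which is special in the sense of Serre. It is classical that $G/H$ is stably rational. We prove that it is rational, in every characteristic. In characteristic zero we obtain the same conclusion whenever $G\to G/H$ has a rational section, and also for many stabilizers with orthogonal, spin or exceptional factors. In particular, $G/H$ is then rational for every $G$ and every connected $H$ whose semisimple part has type $A_1$, $A_2$ or $G_2$.
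\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $G$ be a connected linear algebraic group over an algebraically closed field $k$, and let $H$ be a closed subgroup. The variety $G$ is rational, so $G/H$ is unirational. An old problem in the theory of algebraic groups asks when $G/H$ is rational. For finite $H$ it need not be, by Saltman's counterexamples to Noether's problem \cite{Saltman}. For connected $H$ the problem goes back at least to Haboush \cite{Haboush}; see \cite[Problem 1.1]{CZ}, and see \cite{CTS} for its relation to fields of invariants of linear representations.

In this paper we concentrate on the case in which there is no stable birational obstruction to be overcome. Following Serre \cite{Serre}, one calls $H$ \emph{special} if all $H$-torsors over fields containing $k$ are trivial. Examples are the connected solvable groups, the groups $\GL_n$, $\SL_n$ and $\Sp_{2n}$, and all extensions built from these. If $H$ is special, then $G\to G/H$ has a rational section. Hence $G$ is birational to $(G/H)\times H$, and $G/H$ is stably rational.

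The factor $H$ cannot be cancelled for formal reasons. Indeed, Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCTSS} constructed a non-rational complex threefold $Y$ for which $Y\times\mathbb{P}^3$, and hence $Y\times\SL_2$, is rational. This leaves the following part of the rationality problem.

\begin{Question}
\label{qu:main}
Is $G/H$ rational whenever $H$ is special? Is it rational whenever $G\to G/H$ has a rational section?
\end{Question}

We answer the first question in all characteristics, and the second in characteristic zero (see also Theorem \ref{thm:main}, which holds over arbitrary fields).

\begin{Theorem}
\label{thm:intro}
The variety $G/H$ is rational in each of the following cases:
\begin{enumerate}
\item[(i)] $H$ is special;
\item[(ii)] $\operatorname{char}k=0$ and $G\to G/H$ has a rational section.
\end{enumerate}
\end{Theorem}

The method also reaches homogeneous spaces without a rational section. Consider the groups
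\begin{equation}
\label{eq:list}
\Orth_n\ (n\ge1),\quad \SO_n\ (n\ge3),\quad \Gtwo,\quad \Spin_7,\quad \Spin_8,\quad \Spin_9,\quad \PGL_3.
\end{equation}
Each group $J$ on this list has a standard finite abelian subgroup $D(J)$, described in section \ref{sec:orth}. For $\Orth_n$ it is the group of diagonal matrices.

\begin{Theorem}
\label{thm:orth}
Suppose $\operatorname{char}k=0$ and $H$ has a Levi subgroup $H_0\times J_1\times\cdots\times J_s$, where $H_0$ is special and each $J_i$ is on the list $(\ref{eq:list})$. If $D(J_1)\times\cdots\times D(J_s)$ lies in a torus of $G$, then $G/H$ is rational. This condition always holds when $G$ is special, for instance when $G=\GL_n$.
\end{Theorem}

\begin{Corollary}
\label{cor:small}
Suppose $\operatorname{char}k=0$ and $H$ is connected. If the quotient of $H$ by its radical has type $A_1$, $A_2$ or $G_2$, then $G/H$ is rational, for every $G$.
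\end{Corollary}

We do not decide the rationality of $G/H$ for arbitrary connected $H$.

The proofs compare the two fibrations
$$G/H\ \dashrightarrow\ R\bs G/H\ \dashleftarrow\ R\bs G$$
for a subgroup $R$ which is read off from the representations of $G$ occurring in $k[G/H]$. The variety $R\bs G$ is rational. The generic fiber on the left is an affine space, whose dimension is at least that of the generic fiber on the right. The latter is a homogeneous space of the smaller group $H$, over a larger field. We show that it inherits our hypothesis, so that it is rational by induction.

We close the introduction with an account of earlier work. Rosenlicht \cite{Ros63} proved that homogeneous spaces of connected solvable groups are rational, and it follows that spherical varieties are rational. The closest results are those of Chin and Zhang \cite{CZ}. They proved that $G/H$ is rational if $H$ lies in a Borel subgroup, and if $H$ is connected, $\operatorname{char}k=0$ and $\dim G/H\le10$. They also treated connected subgroups of maximal rank when the simple factors of $G$ have type $A$, type $C$ (if $\operatorname{char}k\ne2$), or type $B_3$ or $G_2$ (if $\operatorname{char}k=0$). Theorem \ref{thm:intro}(i) contains their results for connected solvable $H$ and, on passing to the simply connected group, for types $A$ and $C$. It places no condition on the rank of $H$, the type of $G$ or the dimension of $G/H$.

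The reduction to reductive groups, and the device of cancelling affine factors along the orbits of a solvable group, can be found in \cite[Sects. 2, 3]{CZ}. Our group $R$ is the identity component of the horospherical subgroup attached to $G/H$ by Popov \cite{Popov} and Knop \cite{Knop90}. Step 2 below is a weak form of the local structure theorem of Brion, Luna and Vust \cite{BLV} and of Knop \cite{Knop93}; we include a proof.

\section{Preliminaries: torsors and unipotent subgroups}
\label{sec:prelim}

In this section we fix our conventions and collect some basic results. Throughout, $k$ is algebraically closed and $K$ is an arbitrary field. All group schemes are affine and of finite type. A \emph{group} is a smooth group scheme, and $G_u$ denotes the unipotent radical of $G$. Reductive groups may be disconnected, but \emph{split reductive} groups are connected. Varieties are geometrically integral, and $X\sim Y$ means that $X$ and $Y$ are birational over the base field. Torsors are taken in the fppf topology. Inversion identifies $G/\Sigma$ with $\Sigma\bs G$, and we use whichever is convenient. For standard facts we refer to \cite{Borel,Milne}.

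We need two theorems of Rosenlicht, namely \cite[Thm. 2]{Ros56} and \cite[Thm. 5]{Ros63}; see also \cite{Brion}.

\begin{Lemma}
\label{lem:ros}
\begin{enumerate}
\item[(a)] Let a connected $K$-group $G$ act on a $K$-variety $X$, and let $K'=K(X)^G$. There are a $G$-stable dense open subset $X^\circ$ and an invariant dominant morphism $X^\circ\to Y$, with $K(Y)=K'$, whose generic fiber is a homogeneous space of $G_{K'}$.
\item[(b)] Every homogeneous space of a split unipotent $K$-group is isomorphic to an affine space over $K$.
\end{enumerate}
\end{Lemma}

A $K$-group is \emph{special} if its torsors over all field extensions of $K$ are trivial. By the theorem of Serre and Grothendieck \cite{Serre,Groth}, a split reductive group $H$ is special if and only if $H^{\der}$ is a direct product of groups $\SL_n$ and $\Sp_{2n}$. In that case the Levi quotients of the parabolic subgroups of $H$ are special as well. A $k$-group $H$ is special if and only if it is connected and $H/H_u$ is special.

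Let $\Sigma$ be a subgroup scheme of a $K$-group $G$, and let $F\supseteq K$ be a field. A $\Sigma$-torsor over $F$ \emph{becomes trivial in $G$} if the induced $G$-torsor is trivial. These are exactly the torsors which occur as fibers of $G\to G/\Sigma$ over $F$-points. We say that $\Sigma$ has the \emph{lifting property} in $G$ if all such torsors are trivial, for all $F$. Equivalently, $G(F)\to(G/\Sigma)(F)$ is always surjective. Parabolic subgroups of split reductive groups have this property.

\begin{Lemma}
\label{lem:lift}
\begin{enumerate}
\item[(a)] A special subgroup has the lifting property. A subgroup with the lifting property in a special group is special.
\item[(b)] A subgroup $H$ of a connected $k$-group $G$ has the lifting property if and only if $G\to G/H$ has a rational section.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) follows from the definitions. In (b), a rational section is a lift of the generic point. Conversely, suppose there is a section over a dense open subset. Since $G(k)$ is dense in $G_F$, any $F$-point of $G/H$ can be moved into this subset by an element of $G(k)$. Hence it lifts.
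\end{proof}

\begin{Lemma}
\label{lem:dev}
Let $\Sigma$ be a subgroup scheme of a connected $K$-group $G$.
\begin{enumerate}
\item[(a)] Let $U$ be a split unipotent normal subgroup of $G$, and let $\overline\Sigma$ be the image of $\Sigma$ in $\overline G=G/U$. Then $G/\Sigma\to\overline G/\overline\Sigma$ is surjective on $F$-points for all $F\supseteq K$, and $G/\Sigma\sim(\overline G/\overline\Sigma)\times\mathbb{A}^n$ for some $n$.
\item[(b)] If $G$ is split reductive and $\Sigma$ lies in a parabolic subgroup $P$, then $G/\Sigma\sim(P/\Sigma)\times\mathbb{A}^n$ for some $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The fibers in (a) are homogeneous spaces of $U$, so Lemma \ref{lem:ros}(b) applies to them. In (b), the big cell gives an open subset $P_u^-\times(P/\Sigma)$ of $G/\Sigma$, where $P^-$ is opposite to $P$.
\end{proof}

In positive characteristic we will meet non-reduced stabilizers over imperfect fields. The next lemma takes the place of the Borel--Tits theorem in that situation.

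\begin{Lemma}
\label{lem:par}
Let $H$ be a special split reductive $K$-group. Let $\Sigma\subseteq H$ be a subgroup scheme, and let $I$ be a normal unipotent subgroup scheme of $\Sigma$. Then $H$ has a parabolic $K$-subgroup $Q$ with $\Sigma\subseteq Q$ and $I\subseteq Q_u$. In particular, $H$ has no non-trivial normal unipotent subgroup scheme.
\end{Lemma}

\begin{proof}
We use induction on $\dim H$. If $I=1$, take $Q=H$. Otherwise write $H^{\der}$ as a product of groups $\SL(V)$ and $\Sp(V)$. Since $H/H^{\der}$ is a torus, $I$ lies in $H^{\der}$. Hence $I$ acts non-trivially on one of the spaces $V$, and $0\ne V^I\ne V$.

For a factor $\SL(V)$ put $W=V^I$. For a factor $\Sp(V)$ put $W=V^I\cap(V^I)^\perp$. In the second case $W$ is isotropic, and it is non-zero because $I$ has a fixed vector in the non-zero $I$-module $(V^I)^\perp$. The group $H$ acts on $\mathbb{P}(V)$ through its adjoint group, and the scheme-theoretic stabilizer of $\mathbb{P}(W)$ is a proper parabolic subgroup $Q_1$.

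Locally in the fppf topology, a point of $\Sigma$ is the product of a central point of $H$ and a point of $H^{\der}$ which normalizes $I$. The latter preserves $V^I$, and hence $W$. Thus $\Sigma\subseteq Q_1$. Now apply the induction hypothesis to the images of $\Sigma$ and $I$ in the special group $Q_1/(Q_1)_u$, and let $Q$ be the preimage of the resulting parabolic subgroup. The last assertion is the case $\Sigma=H$.
\end{proof}

\section{Rational sections and rational homogeneous spaces}
\label{sec:main}

Our induction enlarges the base field at each stage, so we state the main result over an arbitrary field $K$.

\begin{Theorem}
\label{thm:main}
Let $H\subseteq G$ be split reductive $K$-groups. Suppose either that $H$ is special, or that $\operatorname{char}K=0$ and $H$ has the lifting property in $G$. Then $G/H$ is rational over $K$.
\end{Theorem}

The proof has five steps. In Step 1 we define the subgroup $R$ and describe $R\bs G$. In Step 2 we bound from below both the dimension of a general $R$-orbit in $G/H$ and its codimension. In Step 3 we identify the generic fibers of the two maps to $R\bs G/H$. In Step 4 we show that the hypothesis of the theorem passes to a smaller pair of groups, and in Step 5 we carry out the induction.

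In Steps 1--3, $G$ is split reductive and $H$ may be any reductive subgroup, connected or not. This generality will be used in section \ref{sec:orth}.

\medbreak
\noindent\textbf{Notation for Step 1:}
Put $X=G/H$. This variety is affine because $H$ is reductive. Fix a split maximal torus $T$ and a Borel subgroup $B=TU$ of $G$. Let $\Lambda$ be the set of weights of $T$ on $K[X]^U$. These weights are dominant, and they form a monoid since $K[X]$ is a domain.

Let $P=P_uL\supseteq B$ be the parabolic subgroup whose Levi subgroup $L\supseteq T$ has as simple roots those $\alpha$ with $\langle\mu,\alpha^\vee\rangle=0$ for all $\mu\in\Lambda$. Let $T_0$ be the largest subtorus of $T$ on which all elements of $\Lambda$ are trivial, and put
$$A=T/T_0,\qquad r=\dim A,\qquad N=\dim P_u.$$
Thus $r$ is the rank of the group generated by $\Lambda$. The coroots of $L$ take values in $T_0$, so $T\to A$ extends to a homomorphism $P\to L\to A$. Its kernel is
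$$R=P_uS,\qquad\text{where }S=T_0L^{\der}.$$
The group $S\cong R/P_u$ is split reductive.

\medbreak
\noindent\textbf{Step 1:} \textit{The subgroup $R$ has the lifting property in $G$. The field $K(R\bs G)$ is generated by $N+r$ algebraically independent eigenfunctions for the right action of $T$.}

\medbreak
\noindent\textbf{Proof of Step 1:}
The subtorus $T_0$ is a direct factor of $T$, so $P\to R\bs P=A$ has a section. Hence $R$ has the lifting property in $P$, which in turn has it in $G$.

The big cell $PP_u^-$ gives a $T$-stable open subset $A\times P_u^-$ of $R\bs G$. The torus $T$ acts by translation on the first factor and by conjugation on the second. A basis of the character group of $A$, together with the root coordinates on $P_u^-$, gives the required generators. \hfill$\Box$

\medbreak
\noindent\textbf{Step 2:} \textit{We have $K(X)^R=K(X)^{P_u}$, and this field has transcendence degree at least $r$ over $K$. The stabilizer in $P_u$ of a general point of $X$ is finite.}

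\medbreak
\noindent\textbf{Proof of Step 2:}
Let $V$ be a finite dimensional $L$-submodule of $K[X]^{P_u}$, and let $\nu$ be a weight of $V$ which is dominant for $L$. Choose a maximal weight $\mu$ of $V$ such that $\mu-\nu$ is a sum of positive roots of $L$. The vectors of weight $\mu$ are fixed by $U\cap L$, so $\mu\in\Lambda$. Therefore $\langle\mu-\nu,\alpha^\vee\rangle\le0$ for all simple roots $\alpha$ of $L$, which forces $\nu=\mu$.

The Weyl group of $L$ fixes $\Lambda$ pointwise, so it follows that all weights of $V$ lie in $\Lambda$. No two of them differ by a non-zero multiple of a root of $L$. Hence the root subgroups of $L$ act trivially on $V$, as does $T_0$. This shows that $S$ acts trivially on $K[X]^{P_u}$.

Since $X$ is affine and $P_u$ is unipotent, $K(X)^{P_u}$ is the fraction field of $K[X]^{P_u}$. Thus $K(X)^R=K(X)^{P_u}$. This field contains $r$ eigenfunctions of $T$ with linearly independent weights, and these are algebraically independent.

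For the last assertion we may assume that $K$ is algebraically closed. Since $\Lambda$ is a monoid, it contains a weight $\lambda$ with $\langle\lambda,\alpha^\vee\rangle>0$ for every simple root $\alpha$ which is not a root of $L$. Let $f\in K[X]^U$ be a non-zero function of weight $\lambda$, and let $V$ now be the $G$-module generated by $f$. We have just seen that $Kf$ is stable under $P$, so $V$ is spanned by $P_u^-f$. Hence $V=Kf\oplus V'$, where each weight of $V'$ is $\lambda$ minus a non-empty sum of roots of $P_u$.

Let $f^*\in V^*$ be the linear form with $f^*(f)=1$ and $f^*(V')=0$. The reduced stabilizer of the line $[f^*]\in\mathbb{P}(V^*)$ contains $B^-$, and $\lambda$ extends to a character of this stabilizer. By the choice of $\lambda$, it is contained in $P^-$. Thus $[f^*]$ has finite stabilizer in $P_u$.

Evaluation gives a $G$-morphism $\varphi:X\to V^*$. Choose a cocharacter $\gamma$ of $T$ which pairs positively with all roots of $P_u$. If $f(x)\ne0$, then
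$$\lim_{t\to0}\ \gamma(t)\,[\varphi(x)]=[f^*].$$
The points of $\mathbb{P}(V^*)$ whose stabilizer in $P_u$ has positive dimension form a closed $T$-stable set. This set does not contain $[f^*]$, so it does not contain $[\varphi(x)]$. Hence $x$ has finite stabilizer in $P_u$. \hfill$\Box$

\medbreak
\noindent\textbf{Step 3:} \textit{Let $K'=K(X)^R$. There is a point $x\in X(K')$ with the following properties, where $E\subseteq G_{K'}$ is the $H$-torsor lying over $x$ and $\Sigma$ is the scheme-theoretic stabilizer of $x$ in $R_{K'}$.}
\begin{enumerate}
\item[(a)] \textit{The extension $K(X)/K'$ is purely transcendental of degree $N$.}
\item[(b)] \textit{The projection $\Sigma\to S_{K'}$ is faithfully flat, and its kernel $I$ is finite and unipotent.}
\item[(c)] \textit{The field $K(R\bs G)$, with its action of $H$, is the function field of the $K'$-scheme $\Sigma\bs E$. The dimension $m$ of this scheme satisfies $m\le N$.}
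\item[(d)] \textit{If $\operatorname{char}K=0$, then $I=1$, and the generic fiber of $G\to X$ is isomorphic to the torsor $E_{K(X)}$.}
\end{enumerate}

\medbreak
\noindent\textbf{Proof of Step 3:}
Apply Lemma \ref{lem:ros}(a) to the action of $R$ on $X$, and let $O\subseteq X_{K'}$ be the generic fiber of $X^\circ\to Y$. By Step 2, every $P_u$-invariant rational function on $O$ lies in $K'$. Hence $P_u$ has a dense open orbit in $O$. This orbit is stable under $R$, because $P_u$ is normal in $R$, and so it is all of $O$. The stabilizers in $P_u$ are finite by Step 2. Lemma \ref{lem:ros}(b) now gives $O\cong\mathbb{A}^N_{K'}$, which proves (a).

Choose any $x\in O(K')$, so that $O\cong R_{K'}/\Sigma$. Since $P_u$ is transitive on $O$, the map $\Sigma\to S_{K'}$ is surjective on geometric points. It is faithfully flat because $S$ is smooth. Its kernel is the stabilizer of $x$ in $P_u$, and (b) follows.

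Let $G^\circ$ denote the preimage of $X^\circ$ in $G$. The generic fiber of $G^\circ\to Y$ is the preimage of $O$, which is $R\times^\Sigma E$. Therefore the generic fiber of $R\bs G^\circ\to Y$ is $\Sigma\bs E$. Since $R\bs G^\circ$ is open in $R\bs G$, Steps 1 and 2 give
$$m=(N+r)-\dim Y\le N.$$
This proves (c).

In characteristic zero a finite unipotent group scheme is trivial. Then $P_u$ acts simply transitively on $O$, and the preimage of $O$ is $P_u\times E\cong O\times E$. This proves (d). \hfill$\Box$

\medbreak
\noindent\textbf{Step 4:} \textit{Assume the hypotheses of Theorem $\ref{thm:main}$. There is a pair of split reductive $K'$-groups $\overline\Sigma\subseteq M$ which satisfies the same hypotheses, such that $\dim M\le\dim H$ and}
$$\Sigma\bs E\ \sim\ (\overline\Sigma\bs M)\times\mathbb{A}^n_{K'}\qquad\textit{for some }n.$$

\medbreak
\noindent\textbf{Proof of Step 4:}
We work over $K'$. In both cases $H$ has the lifting property, so $E=gH$ for some $g\in G(K')$. Put $H'=gHg^{-1}$. This is the stabilizer of $x$ in $G$. Hence $\Sigma=R\cap H'$ and $\Sigma\bs E\cong\Sigma\bs H'$.

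There is a parabolic subgroup $Q$ of $H'$ with $\Sigma\subseteq Q$ and $I\subseteq Q_u$. If $H$ is special, this is Lemma \ref{lem:par}. Otherwise $I=1$, and we take $Q=H'$. Let $M=Q/Q_u$, and let $\overline\Sigma$ be the image of $\Sigma$ in $M$. Lemma \ref{lem:dev} gives the stated birational equivalence. Since $I\subseteq Q_u$, the map $\Sigma\to\overline\Sigma$ factors as
\begin{equation}
\label{eq:factor}
\Sigma\longrightarrow\Sigma/I=S\longrightarrow\overline\Sigma.
\end{equation}
In particular $\overline\Sigma$ is a quotient of $S$, so it is split reductive.

We claim that $\overline\Sigma$ has the lifting property in $M$. Let $F\supseteq K'$ and $y\in(M/\overline\Sigma)(F)$. By Lemma \ref{lem:dev}(a), $y$ comes from an $F$-point of $Q/\Sigma$. Let $\mathcal{E}$ be the $\Sigma$-torsor over that point. The $\overline\Sigma$-torsor over $y$ is induced from $\mathcal{E}$. Now $\mathcal{E}$ becomes trivial in $Q$, and hence in $G$. By Step 1 it already becomes trivial in $R$. Therefore it induces the trivial torsor under $S=R/P_u$, and by (\ref{eq:factor}) also under $\overline\Sigma$. This proves the claim.

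If $H$ is special, then so is $M$, and the claim and Lemma \ref{lem:lift}(a) show that $\overline\Sigma$ is special. \hfill$\Box$

\medbreak
\noindent\textbf{Step 5:} \textit{Under the hypotheses of Theorem $\ref{thm:main}$, the field $K(X)$ is purely transcendental over $K$.}

\medbreak
\noindent\textbf{Proof of Step 5:}
We use induction on $\dim G$, for all base fields at once. If $H=G$ there is nothing to prove. Otherwise $\dim M<\dim G$ in Step 4, so $\overline\Sigma\bs M$ is rational over $K'$. Hence so is $\Sigma\bs E$. By Step 3,
$$K(R\bs G)\cong K'(t_1,\ldots,t_m)\qquad\text{and}\qquad K(X)\cong K'(t_1,\ldots,t_N),$$
where the $t_i$ are indeterminates and $m\le N$. Thus $K(X)$ is isomorphic to a purely transcendental extension of $K(R\bs G)$. The latter field is purely transcendental over $K$ by Step 1. This completes the proof of Theorem \ref{thm:main}. \hfill$\Box$

\begin{proof}[Proof of Theorem $\ref{thm:intro}$]
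In both cases $H$ has the lifting property, by Lemma \ref{lem:lift}. It is connected, since $G$ is birational to $(G/H)\times H$. We use induction on $\dim G$.

Suppose $G_u\ne1$, and let $\overline H$ be the image of $H$ in $\overline G=G/G_u$. By Lemma \ref{lem:dev}(a), $\overline H$ has the lifting property in $\overline G$, and it suffices to show that $\overline G/\overline H$ is rational. If $H$ is special, then so is $\overline H$. Indeed, $\overline H/\overline H_u$ is the quotient of $H/H_u$ by a normal unipotent subgroup scheme, and this subgroup scheme is trivial by Lemma \ref{lem:par}. So the induction hypothesis applies in both cases.

Suppose next that $G$ is reductive and $H_u\ne1$. By the theorem of Borel and Tits \cite{BT}, the normalizer of $H_u$ lies in a proper parabolic subgroup $P$. The lifting property of $H$ in $G$ implies that in $P$. Hence $P/H$ is rational by induction, and so is $G/H$ by Lemma \ref{lem:dev}(b).

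In the remaining case $G$ and $H$ are reductive, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Stabilizers with orthogonal, spin and exceptional factors}
\label{sec:orth}

In this section $\operatorname{char}k=0$. To prove Theorem \ref{thm:orth} we replace $R\bs G$ by its quotient by a finite abelian group. We first define the subgroups $D=D(J)$.
\begin{itemize}
\item For $J=\Orth_n$ or $\SO_n$, let $D$ be the group of diagonal matrices in $J$. Then $J/D$ is the variety of ordered $n$-tuples of pairwise orthogonal non-isotropic lines.
\item The group $\Gtwo$ acts transitively on the triples $(\ell_1,\ell_2,\ell_3)$ of pairwise orthogonal non-isotropic lines of pure octonions with $\ell_3\perp\ell_1\ell_2$. Let $D\cong\mu_2^3$ be the stabilizer of one such triple.
\item For $J=\Spin_7$, $\Spin_8$, $\Spin_9$, let $V$ be the spin, vector and spin representation, of dimension $8$, $8$ and $16$ respectively. It carries an invariant non-degenerate quadratic form, and $J$ is transitive on the non-isotropic lines. The stabilizer $J'$ of a non-isotropic vector is $\Gtwo$, $\Spin_7$, $\Spin_7$ respectively (see \cite{Igusa}). A central involution of $J$ acts on $V$ by $-1$, so the stabilizer of the line is $J'\times\mu_2$. Put $D=D(J')\times\mu_2$.
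\item Fix a primitive cube root of unity $\omega$. The group $\PGL_3$ acts transitively on the pairs of lines $([a],[b])$ spanned by invertible matrices with $ba=\omega ab$. Let $D\cong\mu_3^2$ be the stabilizer of one such pair. It is generated by the classes of $a$ and $b$.
\end{itemize}
For a $J$-torsor $E$, we write ${}^EJ$ for its automorphism group, which is a twisted form of $J$.

\begin{Lemma}
\label{lem:frames}
Let $J$ be on the list $(\ref{eq:list})$, and let $D=D(J)$.
\begin{enumerate}
\item[(a)] For every $J$-torsor $E$ over a field $K\supseteq k$, the quotient $E/D$ is a rational $K$-variety.
\item[(b)] There are a field $F\supseteq k$ and a $J$-torsor $E$ over $F$, induced from a $D$-torsor, such that ${}^EJ$ has no subgroup isomorphic to $\Gm$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The variety $E/D$ is the twist of $J/D$ by $E$. For $\Orth_n$, $\SO_n$ and $\Gtwo$ it parameterizes tuples of lines as above in a quadratic space or an octonion algebra over $K$. Choosing the lines one at a time presents it as a tower of dense open subsets in projectivized vector bundles.

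For the spin groups, $E/(J'\times\mu_2)$ is open in the projective space of the twist of $V$. The generic fiber of $E/D\to E/(J'\times\mu_2)$ has the form $E'/D(J')$ for a $J'$-torsor $E'$. So the assertion for $\Spin_7$ follows from that for $\Gtwo$, and it implies the other two.

For $\PGL_3$, the torsor $E$ gives a central simple algebra $\mathcal{A}$ of degree $3$. The map $([a],[b])\mapsto[a]$ sends $E/D$ onto a dense open subset of the smooth quadric $\mathrm{Trd}(a)=\mathrm{Trd}(a^2)=0$ in $\mathbb{P}(\mathcal{A})$. This quadric has a point over any splitting field of $\mathcal{A}$, and hence over an extension of odd degree. By Springer's theorem it has a $K$-point, so it is rational. The generic fiber is open in a projective plane, since the equation $ba=\omega ab$ is linear in $b$.

(b) Write $D=\mu_p^n$ with $p=2$ or $3$. Let $F=k(t_1,\ldots,t_n)$, and take the $D$-torsor defined by the $p$-th roots of the $t_i$. For $\PGL_3$ we obtain the symbol algebra $(t_1,t_2)_\omega$ or its opposite. This is a division algebra, so its automorphism group contains no $\Gm$.

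In the other cases $J$ has an orthogonal representation with finite kernel on which $D$ acts by pairwise distinct characters. For $\Orth_n$ and $\SO_n$ take the standard representation. For $\Gtwo$ take the pure octonions, where each non-trivial character of $\mu_2^3$ occurs once. For the spin groups take $V$. In the two cases of dimension $8$, its restriction to $\Gtwo$ has summands of dimensions $1$ and $7$. For $\Spin_9$, its restriction to $J'=\Spin_7$ has summands of dimensions $1$, $7$ and $8$, and the center of $J'$ acts non-trivially only on the last one.

The twisted quadratic form is therefore diagonal, and its coefficients are distinct square-free monomials in the $t_i$. Such a form is anisotropic. A subgroup $\Gm$ of ${}^EJ$ would have an eigenvector of non-zero weight, and this vector would be isotropic.
\end{proof}

\begin{Lemma}
\label{lem:toral}
Let $D$ be a finite abelian subgroup of a connected $k$-group $G$.
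\begin{enumerate}
\item[(a)] Suppose $G$ is reductive. If $D$ lies in a torus of $G$ and in a parabolic subgroup $P$, then it lies in a torus of $P$.
\item[(b)] If $G$ is special, then $D$ lies in a torus.
\item[(c)] If $G$ is reductive, $G^{\der}$ is simply connected and $D$ has two generators, then $D$ lies in a torus.
\end{enumerate}
\end{Lemma}

\begin{proof}
These facts are standard; compare \cite{Steinberg}. We use Mostow's theorem that every reductive subgroup lies in a Levi subgroup \cite{Mostow}. We also use Steinberg's theorem that centralizers of semisimple elements are connected when $G$ is reductive and $G^{\der}$ is simply connected.

(a) Let $L$ be a Levi subgroup of $P$ containing $D$. It is the centralizer of a torus $C$. The group $D$ lies in a maximal torus of $Z_G(D)^0$, and being central it lies in all of them. One of these tori contains $C$, and so lies in $L$.

(b) We may assume that $G$ is reductive. If $D$ is central, it lies in every maximal torus. Otherwise $D$ lies in the centralizer of a non-central element of $D$. This centralizer is connected, and its derived group is again a product of groups $\SL_n$ and $\Sp_{2n}$. We conclude by induction on $\dim G$.

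(c) If $d_1$ and $d_2$ generate $D$, take a maximal torus of the connected group $Z_G(d_1)$ which contains $d_2$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:orth}$]
Put $D_i=D(J_i)$ and $D=D_1\times\cdots\times D_s$. The last sentence of the theorem is Lemma \ref{lem:toral}(b).

The two reductions in the proof of Theorem \ref{thm:intro} preserve the present hypotheses. Indeed, a Levi subgroup of $H$ maps isomorphically onto a Levi subgroup of the image of $H$ in $G/G_u$, and Lemma \ref{lem:toral}(a) allows us to pass to a parabolic subgroup containing $H$. We may therefore assume that $G$ is reductive and $H=H_0\times J_1\times\cdots\times J_s$.

We apply Steps 1--3 of section \ref{sec:main}, with $K=k$ and with $T$ chosen to contain $D$. The torsor $E$ is a product $E_0\times E_1\times\cdots\times E_s$ of torsors under the factors of $H$. The group $\Sigma\cong S_{K'}$ acts on $E$ by automorphisms, and hence on each factor.

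We claim that ${}^{E_i}J_i$ contains no $\Gm$ for $i\ge1$. Suppose that it does. By Step 3(d), there is then a dense open subset $X_1\subseteq X$ over which the twist of $J_i$ by the torsor $G\to X$ contains $\Gm$. Take the $D_i$-torsor over $F$ given by Lemma \ref{lem:frames}(b). It becomes trivial in $T$, and hence in $G$. So the induced $H$-torsor is the fiber of $G\to X$ over a point of $X(F)$. Translation by a suitable element of $G(k)$ moves this point into $X_1$ without changing the isomorphism class of the fiber. This contradicts Lemma \ref{lem:frames}(b), and proves the claim.

It follows that for $i\ge1$ the kernel of $\Sigma\to{}^{E_i}J_i$ contains a split maximal torus of $\Sigma$. Being normal, this kernel is all of $\Sigma$. The torsor $E_0$ is trivial because $H_0$ is special. Thus $\Sigma$ embeds in $(H_0)_{K'}$, and
\begin{equation}
\label{eq:product}
(\Sigma\bs E)/D\ \cong\ (\Sigma\bs H_0)\times(E_1/D_1)\times\cdots\times(E_s/D_s).
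\end{equation}

The group $\Sigma$ is special. Since it is split, we may check this over an algebraic closure of $K'$. There $E$ has a point, so the embedding $\Sigma\to H_0\subseteq G$ is conjugate to the inclusion $\Sigma\subseteq R\subseteq G$. Every $\Sigma$-torsor becomes trivial in $H_0$, hence in $G$, and hence in $R$ by Step 1. It is therefore trivial, because $\Sigma\to R/P_u$ is an isomorphism.

By Theorem \ref{thm:main} and Lemma \ref{lem:frames}(a), the variety (\ref{eq:product}) is rational over $K'$. Its function field is $k(R\bs G)^D$, and its dimension is $m\le N$. As in Step 5, we conclude that $k(X)$ is isomorphic to a purely transcendental extension of $k(R\bs G)^D$.

Finally, $D\subseteq T$ acts by characters on the generators of $k(R\bs G)$ found in Step 1. The invariant Laurent monomials in these generators form a free abelian group, and a basis of this group generates $k(R\bs G)^D$. So this field is purely transcendental over $k$.
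\end{proof}

For the type $G_2$ in Corollary \ref{cor:small} we need two known results on simply connected simple groups.
\begin{itemize}
\item The Rost invariant attaches to a torsor over $F$ a class in $H^3(F,\mathbb{Q}/\mathbb{Z}(2))$, which is zero for the trivial torsor. For $\Gtwo$ this class is killed by $2$, and it vanishes only for the trivial torsor. See \cite{GMS}.
\item A commuting triple in the compact form defines a flat bundle on the $3$-torus, which has a Chern--Simons invariant in $\mathbb{R}/\mathbb{Z}$. This invariant vanishes if and only if the triple lies in a torus. For $\Gtwo$ it is killed by $2$. See \cite[Sect. 1]{BFM}.
\end{itemize}
A homomorphism multiplies each of these invariants by its Dynkin index.

\begin{proof}[Proof of Corollary $\ref{cor:small}$]
By Lemma \ref{lem:dev}(a) we may assume that $G$ is reductive. There is a central extension of $G$ by a torus whose derived group is simply connected. Passing to this extension and to the preimage of $H$ changes neither $G/H$ nor the hypothesis. So we may assume that $G^{\der}$ is a product of simply connected simple groups $G^{(j)}$.

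Let $J$ be the derived group of a Levi subgroup of $H$. If $J$ is $\SL_2$ or $\SL_3$, then $H$ is special, and Theorem \ref{thm:intro}(i) applies. Otherwise $J$ is $\PGL_2=\SO_3$, $\PGL_3$ or $\Gtwo$, and the Levi subgroup is the direct product of $J$ and a torus. In the first two cases $D(J)$ has two generators, so Lemma \ref{lem:toral}(c) and Theorem \ref{thm:orth} apply.

Let $J=\Gtwo$, and suppose first that some projection $J\to G^{(j)}$ has odd Dynkin index. Every $H$-torsor over a field is induced from a $J$-torsor. If the latter becomes trivial in $G$, then it becomes trivial in $G^{\der}$, since $G\to G/G^{\der}$ has a section. So it becomes trivial in $G^{(j)}$. Its Rost invariant is then killed by $2$ and by an odd integer, and the torsor is trivial. Thus $H$ has the lifting property, and Theorem \ref{thm:intro}(ii) applies.

Suppose finally that all the Dynkin indices are even. We show that the image of $D(J)\cong\mu_2^3$ in each $G^{(j)}$ lies in a torus. By the Lefschetz principle we may take $k=\mathbb{C}$ and pass to compatible compact forms. The image of a triple of generators of $D(J)$ has Chern--Simons invariant zero, so it lies in a torus. Hence $D(J)$ lies in a torus of $G$, and Theorem \ref{thm:orth} applies.
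\end{proof}

\section{Examples}
\label{sec:examples}

We first illustrate the induction, and then give some applications.

\begin{Example}
Let $G=\SL_n$, and let $H=\SL_d$ be embedded as a block, with $n/2<d<n$. The monoid $\Lambda$ is generated by the fundamental weights $\varpi_i$ with $i\le n-d$ or $i\ge d$, and $S=\SL_{2d-n}$. In characteristic zero, taking $Q=H'$ in Step 4 replaces the pair $(\SL_n,\SL_d)$ by $(\SL_d,\SL_{2d-n})$. So even for these familiar varieties, the induction can pass through arbitrarily many base fields.
\end{Example}

\begin{Example}
Suppose $\operatorname{char}k=0$. By Corollary \ref{cor:small}, the quotient of any connected group by the image of any homomorphism from $\SL_2$, $\SL_3$ or $\Gtwo$ is rational. One instance is the quotient of $\mathrm{E}_8$ by its principal $\PGL_2$, which has dimension $245$. By Theorem \ref{thm:orth}, the variety $\GL(V)/H$ is rational for every faithful representation $V$ of a direct product $H$ of groups $\GL_n$, $\SL_n$, $\Sp_{2n}$ and groups from the list (\ref{eq:list}).
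\end{Example}

\begin{Example}
The unit group of a finite dimensional $k$-algebra is special, since its reductive quotient is a product of general linear groups. Theorem \ref{thm:intro}(i) therefore applies, in any characteristic, to every orbit of a connected group whose scheme-theoretic stabilizer is such a unit group. This includes the orbits in module varieties, and the orbits of the automorphism group of a finite dimensional module on its Grassmannians of submodules. The closures of all these orbits are rational.
\end{Example}

\begin{ConQuestions}
Let $H$ be a connected subgroup of a connected $k$-group $G$.
\begin{itemize}
\item[(1)] Does Theorem \ref{thm:intro}(ii) hold in positive characteristic? Our proof would require a version of Lemma \ref{lem:par} for groups which are not special.
\item[(2)] Is $G/H$ rational whenever $H$ has type $B_2$? Theorem \ref{thm:orth} covers those embeddings of $\SO_5$ for which $D(\SO_5)$ lies in a torus of $G$.
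\item[(3)] Can $G/H$ be stably rational without being rational?
\end{itemize}
\end{ConQuestions}

\end{document}
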